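# Fixed-Parameter Tractability of the Weighted Rural Postman Problem via Derivative Compression

Claude

*Autonomous unpublished manuscript*

## Abstract

Many algorithms in combinatorial optimization encode the feasible solutions as the monomials of a short sum of Pfaffians. For instance, this is how one finds a shortest closed walk through a set of required edges with few connected components. These algorithms store weights in exponents, so their running time is exponential in the number of bits of the weights. We introduce Derivative Compression and Scaling (DeCS), a randomized algorithm that removes this dependence. Given a sum of $r$ read-once Pfaffians in $n$ variables and weights up to $W$, DeCS finds a monomial of minimum weight in time $r^{O((\log\log r)^2)}(n\log W)^{O(1)}$. As a consequence, the directed and undirected Rural Postman Problems with arbitrary nonnegative weights are randomized fixed-parameter tractable in the number of required components. This answers a long-standing question that Gutin, Wahlström and Yeo had answered for polynomially bounded weights. We also obtain fixed-parameter algorithms, with arbitrary weights, for minimum-weight exact matching and for maximum cut on surfaces.

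## 1 Introduction

### 1.1 Motivation

In the *Rural Postman Problem*, we are given a directed or undirected graph with nonnegative integer lengths and a set of required edges. We seek a shortest closed walk that traverses every required edge. The problem models mail delivery, garbage collection and snow removal, and it is NP-hard (Lenstra and Rinnooy Kan, 1976). However, it is solvable in polynomial time when the required edges form a constant number $k$ of connected components (Frederickson, 1979).

The degree of that polynomial grows with $k$. Is the problem *fixed-parameter tractable*, that is, solvable in time $f(k)$ times a fixed polynomial in the input length? Sorge et al. (2012) noted that this question had already been open for more than thirty years. Gutin et al. (2017) gave a randomized algorithm with $f(k)=2^k$, but only for polynomially bounded lengths.

The restriction comes from the method. One writes down a polynomial whose monomials are the feasible solutions, multiplies the variable of edge $e$ by $t^{w_e}$, and finds the lowest power of $t$ by interpolation. If the weights are written in binary, the degree in $t$ is exponential. Nor can one optimize each Pfaffian separately, since the cheap infeasible solutions cancel only after the Pfaffians are added. Many other algebraic algorithms have the same limitation, so we study it in general.

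### 1.2 Problem Statement

A *read-once Pfaffian* over a field is a polynomial
$$f(z)=\alpha\,\mathrm{Pf}\Big(M+\sum_{e=1}^n z_e\,(u_ev_e^T-v_eu_e^T)\Big),$$
where $\alpha$ is a scalar, $M$ is an alternating matrix of even order, and $u_e,v_e$ are vectors. Such a polynomial is multilinear. We call a polynomial an *$r$-sum* if, over some extension field, it is a sum of at most $r$ read-once Pfaffians. We give two examples before stating the problem.

**Example 1** (Perfect matchings). Take a loopless multigraph with an even number of vertices. Let $M=0$, and let $u_e,v_e$ be the unit vectors of the ends of edge $e$. This gives the Pfaffian of the Tutte matrix, $\mathcal P(z)=\sum_S\pm\prod_{e\in S}z_e$, where $S$ ranges over the perfect matchings.

**Example 2** (Matchings that meet given sets). Let $E_1,\dots,E_k$ be sets of edges. For $I\subseteq\{1,\dots,k\}$, obtain $\mathcal P_I$ from $\mathcal P$ by setting the variables of $\bigcup_{i\in I}E_i$ to zero. By inclusion–exclusion, the monomials of the $2^k$-sum $\sum_I(-1)^{|I|}\mathcal P_I$ are exactly the perfect matchings that meet every $E_i$.

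**Definition 1.1** (Minimum-weight monomial). Fix a prime $p$. We are given integers $n$ and $r\ge16$, weights $w\in\{0,\dots,W\}^n$, and an oracle that evaluates an $r$-sum $F\in\mathbb F_p[z_1,\dots,z_n]$ over finite extensions of $\mathbb F_p$. We must either report that $F=0$ or solve
$$\min\ \sum_{e\in S}w_e\qquad\text{s.t. }\prod_{e\in S}z_e\text{ has a nonzero coefficient in }F.$$

### 1.3 Contribution

We introduce an algorithm for this problem, *Derivative Compression and Scaling* (DeCS), with the following guarantee.

**Theorem 1.2.** *DeCS solves the problem in Definition 1.1 with probability at least $2/3$. Its running time and its number of oracle calls are at most*
$$r^{O((\log\log r)^2)}\,(n\log W)^{O(1)}.$$

The exponent of $n$ does not depend on $r$. This has three consequences, all for weights written in binary. Below, $O^*$ hides a fixed polynomial in the input length.

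**Rural Postman**: The directed and undirected problems with $k$ required components can be solved in randomized time $O^*(2^{O(k\log^2k)})$.

**Exact matching**: A minimum-weight perfect matching with exactly $k$ red edges can be found in randomized time $O^*(k^{O((\log\log k)^2)})$.

**Maximum cut**: A maximum cut of a graph embedded in a surface of Euler genus $g$ can be found in randomized time $O^*(2^{O(g\log^2g)})$, for weights of either sign.

DeCS reads the weights one bit at a time. After each bit, it learns a short description of the nearly optimal part of $F$, which replaces all earlier computation. The main work is to show that a description of fixed-parameter size exists and can be learned.

### 1.4 Related Literature

The closest work is that of Gutin et al. (2017), described above. Sorge et al. (2012) showed that the directed Rural Postman Problem is equivalent, under parameterized reductions, to *Conjoining Bipartite Matching*, which is a case of Example 2. Our reduction in Section 3 follows their idea. Gutin et al. (2017) and Marx and Pilipczuk (2014) solved the matching problem for polynomially bounded weights. See van Bevern et al. (2020) for other parameterized results. To our knowledge, the bound on the weights has not been removed before.

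Exact matching was introduced by Papadimitriou and Yannakakis (1982). The randomized algorithm of Mulmuley et al. (1987) also minimizes a polynomially bounded weight. For binary weights, El Maalouly et al. (2025) list even a parity-constrained variant as open. Similarly, the maximum cut algorithm of Galluccio et al. (2001) for graphs on surfaces needs polynomially bounded weights.

More is known when there is a single term. Iwata and Kobayashi (2022) solved weighted linear matroid parity deterministically. Chatterjee et al. (2023) showed that determinants with rank-one coefficients are closed under limits. Aravind et al. (2026) learned one such determinant using a random shift and principal minors of low order. DeCS treats sums, and it never recovers the individual terms.

We use several familiar ideas. Scaling goes back to Edmonds and Karp (1972). Alternating a self-reduction with a learning algorithm is due to Impagliazzo and Wigderson (2001), and evaluating along a random line is due to Beaver and Feigenbaum (1990). Agrawal et al. (2013) showed that a shift can concentrate a polynomial on derivatives of logarithmic order. Our rank bound is in the spirit of the projected partial derivatives of Garg et al. (2020). Lastly, our compression step combines a sampling argument in the style of Clarkson (1995) with an elementary form of the container method (Balogh et al., 2015; Saxton and Thomason, 2015). We prove the forms that we need.

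### 1.5 Notation

Let $[n]=\{1,\dots,n\}$ and $z^S=\prod_{e\in S}z_e$. For a set or sequence $P$ of indices, $\partial_P$ is the corresponding iterated partial derivative. On multilinear polynomials, $\partial_P=0$ whenever $P$ repeats an index. We write $[t^d]G$ for the coefficient of $t^d$ in $G$. For an integer vector $\beta$, we write $t^\beta z=(t^{\beta_1}z_1,\dots,t^{\beta_n}z_n)$. Logarithms are to base two, and in running times they are understood to be at least one.

DeCS works over a finite extension $K$ of $\mathbb F_p$, chosen in Appendix A.5. Throughout,
$$N=n+1,\qquad \Lambda=K[t]/(t^N),\qquad s=2^{16}\lceil\log r\rceil,\qquad \ell=\log\log r.$$
Note that $2^s=r^{O(1)}$. A *step* is an oracle call or a computation with $(nr)^{O(1)}$ operations in $K$.

### 1.6 Outline

Section 2 develops DeCS. Sections 3, 4 and 5 apply it to the Rural Postman Problem, exact matching and maximum cut. Section 6 discusses what remains open. The proofs for Section 2, and the proof of Theorem 1.2, are in Appendix A.

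## 2 Derivative Compression and Scaling for Minimum-Weight Monomials

### 2.1 Scaling the weights

Assume $F\neq0$. We first replace $w_e$ by $2^nw_e+2^{e-1}$. The optimal set is then unique and is optimal for the original weights. It can be read from the last $n$ bits of the optimal value, so it suffices to compute that value.

Let $L$ be the largest bit length of the new weights. For $0\le j\le L$, put $w^{(j)}=\lfloor w/2^j\rfloor$, and let $\mu_j$ be the least $w^{(j)}$-weight of a monomial of $F$. Define
$$G_j(t,z)=t^{-\mu_j}F(t^{w^{(j)}}z)\in\mathbb F_p[t][z].$$
Then $G_L=F$, and $G_j(0,z)\neq0$ for all $j$. Each $G_j$ is an $r$-sum when viewed as a polynomial in $z$ over $\mathbb F_p(t)$. Writing $w^{(j)}=2w^{(j+1)}+\beta$ with $\beta\in\{0,1\}^n$, we have
$$G_{j+1}(t^2,t^\beta z)=t^{\delta_j}G_j(t,z),\qquad \delta_j=\mu_j-2\mu_{j+1}\in\{0,\dots,n\}.\tag{2.1}$$

Suppose we can evaluate $G_{j+1}$ modulo $t^N$ on $K^n$. For $z\in K^n$, the polynomial $G_{j+1}(t,\lambda^\beta z)$ has degree at most $n$ in $\lambda$, so $n+1$ evaluations determine it modulo $t^N$. Substituting $(t^2,t)$ for $(t,\lambda)$ gives the left side of (2.1) modulo $t^{2N}$. Since $2N-\delta_j\ge N$, we obtain $G_j(t,z)$ modulo $t^N$ once $\delta_j$ is known.

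Thus no precision is lost. However, direct recursion would cost $(n+1)^L$ evaluations. We need a description of $G_j$ modulo $t^N$ that does not refer to $G_{j+1}$.

### 2.2 Redundancy among the derivatives

Fix an $r$-sum $G\in\mathbb F_p[t][z]$. From now on, the values of $G$ and its $z$-derivatives at points $\xi\in K^n$ are taken in $\Lambda$.

A *derivative matrix of type $(A,b)$* has entries $\partial_Y\partial_P\partial_QG$. Here $Y$ is a fixed sequence, the rows are labelled by sequences $P$ in a set $A\subseteq[n]$, and the columns are labelled by sequences $Q$ in $[n]$ of length at most $b$. Labels may repeat. A row of a matrix over $\Lambda$ is *redundant* if it is a $\Lambda$-linear combination of the other rows, and likewise for columns.

**Proposition 2.1.** *Let $H$ be a derivative matrix of type $(A,b)$, and let*
$$\rho=r\sum_{i\le2b}\binom{2|A|}{i}.$$
*For every $\xi\in K^n$, all but at most $\rho$ rows of $H(\xi)$ are redundant. The same holds for columns.*

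An entry whose row and column are both redundant is determined by the other entries. We want to differentiate this relation, which requires it to persist near $\xi$. Let $\Gamma=2^{s+1}(r^{20}n)^{11}$, which will bound the dimensions of all our derivative matrices.

**Definition 2.2** (Generic point). Consider all square matrices of order at most $N\Gamma$ whose entries are zero or have the form $[t^d]\partial_SG$ with $d<N$ and $S\subseteq[n]$. A point $\xi\in K^n$ is *generic for $G$* if every such matrix that is nonsingular over $K(z)$ is nonsingular at $\xi$.

**Proposition 2.3.** *Let $\xi$ be generic, and let $H$ be a derivative matrix with at most $\Gamma$ rows and at most $\Gamma$ columns. Suppose that row $i$ and column $j$ of $H(\xi)$ are redundant. Let $Z\subseteq[n]$ with $|Z|\le s+1$. Then $\partial_ZH_{ij}(\xi)$ can be computed in one step from the values*
$$\partial_{Z'}H_{i'j'}(\xi),\qquad Z'\subseteq Z,\quad (i',j')\ne(i,j).$$

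As a first consequence, derivatives of order above $s$ carry no new information.

**Proposition 2.4.** *Let $\xi$ be generic and $|S|=s+1$. Then $\partial_SG(\xi)$ can be computed in one step from the values $\partial_{S'}G(\xi)$ with $S'\subsetneq S$.*

It would therefore suffice to store all derivatives of order at most $s$. There are about $n^s$ of them, which for the Rural Postman Problem is no better than Frederickson's bound. We must compress them.

### 2.3 Compressing the derivatives

We now construct a data structure, called a *sketch*, for the derivatives at one point $\xi$. Let $Y$ be a sequence, let $V\subseteq[n]$, and let $h\le s$. Write $g_S=\partial_Y\partial_SG(\xi)$. Algorithm 1 builds a sketch from an oracle for the values $g_S$ with $S\subseteq V$ and $|S|\le h$. Algorithm 2 recovers any of these values without the oracle.

The idea is to sample a small set $U$ of variables. Most tuples of variables can be traded for tuples that use some variables of $U$. The sets in which no trade is possible may be numerous, but they lie in a few small *containers*, which we sketch recursively.

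**Algorithm 1:** $\mathrm{Build}(Y,V,h)$.

1. Let $m=|V|$. If $m\le s^{1000}$, store all the values and stop. Otherwise put $b=\lceil20\log r/\log m\rceil$ and $J=11b$. If $h<J$, store all the values and stop.
2. Draw $J$ lists of independent uniform elements of $V$. The first $10b$ lists have length $\lceil m^{1/20}\rceil-1$, and the last $b$ have length $\lceil m^{1/2}\rceil-1$. Let $U$ be the set of elements drawn.
3. For each $y\in V^J$, temporarily append $y_i$ to the $i$th list for every $i$, and form a derivative matrix $H_y$ as follows. A row chooses one position in each of the first $10b$ lists, and a column chooses one position in each of the last $b$ lists. The entry is the derivative of $\partial_YG$ by the $J$ chosen elements. The *corner* is the entry that chooses all the appended positions. Record $y$ as *reducible* if the row and the column of the corner are both redundant in $H_y(\xi)$.
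4. For each sequence $x$ in $V$ of length at most $J$, let $\Phi(x)$ be the fraction of its extensions to $V^J$ that are not reducible. If $\Phi(\emptyset)>m^{-J/55}$, return to line 2.
5. For each sequence $x$ of length less than $J$, store the child sketch $\mathrm{Build}(Y,V_x,h)$ of the container
$$V_x=U\cup\{\text{entries of }x\}\cup\{e\in V:\Phi(xe)\ge m^{1/60}\Phi(x)>0\}.$$

**Algorithm 2:** $\mathrm{Query}(S)$.

1. If all the values are stored, return $g_S$.
2. For each $S'\subseteq S\setminus U$, in order of increasing size, construct a temporary sketch $\mathcal D_{S'}=\mathrm{Build}(YS',U,h-|S'|)$. Answer its oracle calls, which ask for values $g_{S'\cup T}$ with $T\subseteq U$, as follows.
   - (a) If $S'$ contains no reducible tuple of distinct elements, query a child whose container includes $S'$.
   - (b) Otherwise, let $y$ be such a tuple. Apply Proposition 2.3 to the corner of $H_y$ with $Z=(S'\setminus y)\cup T$. Obtain the required values by querying the sketches $\mathcal D_{S''}$ with $S''\subsetneq S'$.
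3. Return the answer of $\mathcal D_{S\setminus U}$ to the query $S\cap U$.

Each trade introduces new variables of $U$, so naive repetition would visit too many derivatives. Algorithm 2 avoids this by compressing again after every trade.

**Proposition 2.5.** *If $\xi$ is generic, then every query is answered correctly. Both algorithms take at most $n^{O(1)}r^{O(\ell^2)}$ steps in expectation.*

### 2.4 Evaluating from a sketch, and the full algorithm

Call the output of $\mathrm{Build}(\emptyset,[n],s)$ a *full sketch* of $G$ at $\xi$. A full sketch can be moved. If $\xi'$ differs from $\xi$ only in coordinate $e$, then multilinearity gives
$$\partial_SG(\xi')=\partial_SG(\xi)+(\xi'_e-\xi_e)\,\partial_e\partial_SG(\xi).\tag{2.2}$$
For $|S|\le s$ and generic $\xi$, Proposition 2.4 computes the right side from at most $2^{s+2}$ queries. This is the oracle needed to build a full sketch at $\xi'$. The old sketch is no longer used afterwards, so the costs of successive moves add.

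To evaluate $G$ at an arbitrary $z\in K^n$, draw a uniform $\eta\in K^n$. For each of $n+1$ distinct nonzero $\lambda\in K$, move a copy of the sketch from $\xi$ to $z+\lambda\eta$, one coordinate at a time, and query the empty set. Then interpolate to $\lambda=0$. If all the points visited are generic, this returns $G(z)$ in an expected $n^{O(1)}r^{O(\ell^2)}$ steps.

Conversely, evaluations give derivatives. With $\mathbf 1_{S'}$ the indicator vector of $S'$,
$$\partial_SG(\xi)=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}G(\xi+\mathbf 1_{S'}).\tag{2.3}$$

**Algorithm 3:** DeCS.

1. Evaluate $F$ at a uniform point of $K^n$. If the value is zero, report that $F=0$.
2. For $j=L-1,\dots,0$, do the following. Evaluate $G_{j+1}$ with the oracle if $j=L-1$, and with its stored full sketch otherwise.
   - (a) Draw a uniform $\xi_j\in K^n$. Set $\delta_j$ to the least exponent of $t$ in the left side of (2.1) at $z=\xi_j$.
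   - (b) Build and store a full sketch of $G_j$ at $\xi_j$, answering oracle calls by (2.3) and (2.1).
3. Return the set encoded by the last $n$ bits of $\mu_0=\sum_j2^j\delta_j$.

Appendix A.5 shows that Algorithm 3, with a cap on its number of steps, satisfies Theorem 1.2. Since the correct output is unique, repetition and a majority vote make the error probability exponentially small.

## 3 Application to the Rural Postman Problem

We first apply Theorem 1.2 to Example 2, with $r=\max(16,2^k)$. The oracle computes $2^k$ Pfaffians by Gaussian elimination. This gives the following result, which includes Conjoining Bipartite Matching.

**Proposition 3.1.** *Given a multigraph with nonnegative binary weights and edge sets $E_1,\dots,E_k$, one can find a minimum-weight perfect matching that meets every $E_i$, or report that none exists, in randomized time $O^*(2^{O(k\log^2k)})$.*

**Theorem 3.2.** *The directed and undirected Rural Postman Problems with nonnegative binary lengths can be solved in randomized time $O^*(2^{O(k\log^2k)})$. Here $k$ is the number of (weakly) connected components formed by the required edges.*

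*Proof.* Let $R\ne\emptyset$ be the set of required edges, let $V_R$ be the set of their ends, and let $d$ be the shortest-path distance. We may assume that $d$ is finite on $V_R\times V_R$, since otherwise there is no solution. A *link* is a pair $(u,v)\in V_R\times V_R$, viewed as an extra edge of cost $d(u,v)$.

Call a multiset $D$ of links an *extension* if $R+D$ is connected and Eulerian. An Euler tour of $R+D$ expands into a feasible walk. Conversely, given a feasible walk, mark one traversal of each required edge and replace the stretches between the marks by links. Hence it suffices to find a cheapest extension.

*The auxiliary multigraph.* Each node has a location in $V_R$.

- In the directed case, let $q$ be the indegree minus the outdegree of $v$ in $R$. Place $q$ *sources* at $v$ if $q>0$, and $-q$ *sinks* if $q<0$. In the undirected case, place one node at each vertex of odd degree in $R$.
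- For each link $\pi=(u,v)$ between different components, place a sink $\pi^-$ at $u$ and a source $\pi^+$ at $v$. Join them by an *idle edge* of weight zero.
- Join every source to every sink by a *travel edge*. In the undirected case, join every two distinct nodes. The weight is the distance from the location of the first node to that of the second, plus the cost of $\pi$ for each end of the form $\pi^-$.

This multigraph has polynomial size. For a pair $\tau$ of components, let $E_\tau$ consist of the travel edges incident with some $\pi^-$ such that $\pi$ joins the two components of $\tau$. For each of the $k^{k-2}$ trees $\mathcal T$ on the set of components, use Proposition 3.1 to find a cheapest perfect matching that meets $E_\tau$ for every edge $\tau$ of $\mathcal T$. Repeat each run $O(k\log k)$ times, so that all answers are correct with probability at least $2/3$. We show that the best matching found gives a cheapest extension.

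*From matchings to extensions.* Given such a matching, call $\pi$ *active* if its idle edge is unused. Then both $\pi^-$ and $\pi^+$ are covered by travel edges. Let $D$ contain the active links and, for each travel edge used, the link between the locations of its ends. The cost of $D$ is the weight of the matching. The nodes covered by travel edges record exactly the imbalances (or parities) of $R$ plus the active links, and the remaining links cancel them. The active links join the components along every edge of $\mathcal T$. Thus $D$ is an extension.

*From extensions to matchings.* Given an extension $D$, choose $k-1$ links $D_0\subseteq D$ that form a tree $\mathcal T$ on the components. Use the idle edge of every link outside $D_0$. In the directed case, the outdegree minus the indegree of $D\setminus D_0$ at each vertex equals the number of unmatched sources minus the number of unmatched sinks there. In the undirected case, its degree has the parity of the number of unmatched nodes there.

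So $D\setminus D_0$ splits into closed walks and possibly empty walks that pair up the unmatched nodes, from source to sink in the directed case. Use the corresponding travel edges. The resulting perfect matching meets $E_\tau$ for every edge $\tau$ of $\mathcal T$. By the triangle inequality, its weight is at most the cost of $D$. ∎

## 4 Application to exact matching

Selecting exactly $k$ red edges by interpolation takes a number of Pfaffians that grows with the graph. Since DeCS permits large weights, we can count modulo a small number and let the weights do the rest.

**Theorem 4.1.** *Given a multigraph with red and blue edges, binary integer weights and an integer $k\ge0$, one can find a minimum-weight perfect matching with exactly $k$ red edges, or report that none exists, in randomized time $O^*(k^{O((\log\log k)^2)})$.*

*Proof.* Let $n$ be the number of edges, and assume that the number of vertices is even. All perfect matchings have the same size, so we may shift the weights into a range $\{0,\dots,W\}$. Then add $nW+1$ to the weight of every red edge.

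Let $q$ be the odd member of $\{k+1,k+2\}$, and let $\omega$ be a primitive $q$th root of unity over $\mathbb F_2$. Obtain $\mathcal P(x,z)$ from Example 1 by multiplying each red variable by $x$. The $q$-sum
$$F(z)=q^{-1}\sum_{i=0}^{q-1}\omega^{-ik}\,\mathcal P(\omega^i,z)\in\mathbb F_2[z]$$
enumerates the perfect matchings whose number of red edges is congruent to $k$ modulo $q$. We evaluate it in polynomial time by interpolating $\mathcal P$ in $x$ and adding the appropriate coefficients.

Its minimum-weight monomial first minimizes the number of red edges and then the original weight. Since $k<q$, that number equals $k$ exactly when the instance is feasible. Now apply Theorem 1.2. ∎

In particular, for every $k$ the running time is at most $n^{O((\log\log n)^2)}(\log W)^{O(1)}$.

## 5 Application to maximum cut on surfaces

With weights of both signs, maximum cut is the problem of finding a ground state of an Ising spin glass without external field. The next result removes the bound on the weights from the optimization result of Galluccio et al. (2001), while remaining fixed-parameter tractable in the genus.

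**Theorem 5.1.** *Given a connected graph with binary integer weights and a cellular embedding in a closed surface of Euler genus $g$, one can find a maximum cut in randomized time $O^*(2^{O(g\log^2g)})$.*

*Proof.* An edge set $X$ is a cut exactly when it is orthogonal over $\mathbb F_2$ to the cycle space. By Euler's formula, the face boundaries span a subspace of codimension $g$ in the cycle space. Find cycles $C_1,\dots,C_g$ that span it together with the face boundaries.

Create one node for each side of each edge $e$, and join the two nodes of $e$ by an edge $\hat e$ of weight $-w_e$. Join the nodes of each face into a clique with edges of weight zero, adding one extra node to the clique if their number is odd. There is a perfect matching with $\{e:\hat e\text{ is used}\}=X$ exactly when each face has an even number of sides in $X$. This says that $X$ is orthogonal to all face boundaries.

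Work over $\mathbb F_3$. For $I\subseteq[g]$, take the polynomial of Example 1 for this auxiliary graph, and multiply each variable $z_{\hat e}$ by $(-1)^{|\{i\in I:\,e\in C_i\}|}$. The average of these $2^g$ polynomials enumerates the perfect matchings for which every $|X\cap C_i|$ is even, that is, for which $X$ is a cut. Shift the weights to be nonnegative and apply Theorem 1.2. ∎

## 6 Discussion

DeCS shows that large weights do not obstruct fixed-parameter tractability for problems described by a short sum of read-once Pfaffians. We have not optimized the constants, which are far too large for practical use. We leave two questions open.

First, can the factor $r^{O((\log\log r)^2)}$ be replaced by a polynomial in $r$? This would give a randomized polynomial-time algorithm for minimum-weight exact matching. The loss arises only in Proposition 2.5.

Second, can the randomness be removed? For the Rural Postman Problem, we know of no deterministic fixed-parameter algorithm even for polynomially bounded lengths.

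## A Further details on DeCS

### A.1 Proof of Proposition 2.1

We use two standard identities. Let $M$ be an invertible alternating matrix. For a sequence $S$, let $X_S$ have the columns $u_e,v_e$ for $e\in S$, in order, and let $\Omega_S=X_S^TM^{-1}X_S$. Then
$$\mathrm{Pf}\begin{pmatrix}M&X_S\\-X_S^T&0\end{pmatrix}=\mathrm{Pf}(M)\,\mathrm{Pf}(\Omega_S),\tag{A.1}$$
$$\mathrm{Pf}\Big(M+\sum_ey_e(u_ev_e^T-v_eu_e^T)\Big)=\mathrm{Pf}(M)\sum_{S\subseteq[n]}(-1)^{|S|}y^S\,\mathrm{Pf}(\Omega_S).\tag{A.2}$$
The first is the Schur complement formula. The second is Wick's formula. To derive it, take $S=[n]$ in (A.1), replace the zero block by $\bigoplus_e y_e^{-1}\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and compare the two Schur complements.

Let $f=\alpha\,\mathrm{Pf}(M(z))$ be a nonzero read-once Pfaffian, and apply these identities to $M(z)$ over the field of rational functions in $z$. By (A.2),
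$$\partial_Sf=(-1)^{|S|}f\,\mathrm{Pf}(\Omega_S).\tag{A.3}$$
This also holds when $S$ repeats an index, since both sides are then zero. By (A.1) and (A.3), each derivative $\partial_Yf$ is again a read-once Pfaffian: use the bordered matrix and pad the vectors with zeros. Thus $\partial_YG$ is an $r$-sum, and we may assume that $Y$ is empty.

Consider the matrix $(\partial_P\partial_Qf)_{P,Q}$ for one term $f$. Rows with a repeated index are zero. In the other rows, list $P$ in a fixed order of $A$. Expand $\mathrm{Pf}(\Omega_{PQ})$ as a sum over pairings of the columns of $X_{PQ}$. Group the pairings by the set $I$ of columns of $X_P$ that are paired with columns of $X_Q$. Then $I$ is a set of at most $2b$ of the $2|A|$ columns of $X_A$.

Moving the columns of $I$ to the end of $X_P$ gives a sign that depends only on $(P,I)$. The sum over the group then factors into the Pfaffian on the remaining columns of $X_P$ and a quantity that depends only on $(I,Q)$. So each $I$ contributes a matrix of rank at most one. Using (A.3) and adding the $r$ terms, we see that $H$ has rank at most $\rho$. Equivalently, its minors of order $\rho+1$ are zero in $\mathbb F_p[t][z]$.

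Now substitute $z=\xi$ without reducing modulo $t^N$. The rows generate a free $K[[t]]$-module of rank at most $\rho$. By Nakayama's lemma, some set of at most $\rho$ rows generates this module. Every other row is redundant modulo $t^N$. The same argument applies to columns. ∎

### A.2 Proof of Proposition 2.3

Put the distinguished row and column last. Let $\mathcal O\subset K(z)$ be the ring of rational functions whose denominators do not vanish at $\xi$.

First, we lift the two relations from $\Lambda$ to $\mathcal O[t]/(t^N)$. Expressing the last row through the others modulo $t^N$ amounts to a linear system $E(z)c=a(z)$ for the $t$-coefficients of the multipliers. It has at most $N\Gamma$ equations, and every entry of $E$ and $a$ is zero or of the form $[t^d]\partial_SG$. Since $\xi$ is generic, $E$ and $(E\mid a)$ have the same ranks at $\xi$ as over $K(z)$. The system is solvable at $\xi$, so these ranks are all equal. Cramer's rule, applied to a largest minor of $E$ that is nonzero at $\xi$, gives a solution over $\mathcal O$. The last column is treated in the same way.

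Next, let $\Lambda'=\Lambda[\varepsilon_e:e\in Z]/(\varepsilon_e^2:e\in Z)$. Substitute $z_e=\xi_e+\varepsilon_e$ for $e\in Z$, and $z_e=\xi_e$ otherwise. Denominators become units, so this is a homomorphism $\mathcal O[t]/(t^N)\to\Lambda'$. It sends a multilinear polynomial $f$ to $\sum_{Z'\subseteq Z}\varepsilon^{Z'}\partial_{Z'}f(\xi)$. Write the image of $H$ as
$$\begin{pmatrix}H_0&v\\u^T&x\end{pmatrix}.$$
We are given $H_0$, $u$ and $v$, and we want the coefficient of $\varepsilon^Z$ in $x$. The lifted relations give vectors $c,d$ over $\Lambda'$ with
$$c^TH_0=u^T,\qquad H_0d=v,\qquad u^Td=x.$$
Find any solution $\hat c$ of $\hat c^TH_0=u^T$. This is a solvable linear system over $K$ with at most $N\Gamma2^{s+1}=(nr)^{O(1)}$ equations and unknowns. Then $\hat c^Tv=\hat c^TH_0d=u^Td=x$. ∎

### A.3 Proof of Proposition 2.4

Let $\kappa=\lceil\log r\rceil$. Choose disjoint sets $A,B\subseteq S$ with $|A|=40\kappa$ and $|B|=2^{15}\kappa$. Form the derivative matrix, with $Y$ empty, whose rows are the subsets of $A$ of size $20\kappa$ and whose columns are the subsets of $B$ of size $\kappa$. Its value at $\xi$ is known. It has at least $2^{20\kappa}$ rows and $2^{15\kappa}$ columns, and at most $2^{s+1}\le\Gamma$ of each. In Proposition 2.1,
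$$\rho\le2^\kappa(40\mathrm e)^{2\kappa}<2^{15\kappa}.$$
So linear algebra over $K$ finds a redundant row $P$ and a redundant column $Q$.

Apply Proposition 2.3 with $Z=S\setminus(P\cup Q)$. Any other entry $(P',Q')$ omits an element of $P\cup Q$, and that element is not in $Z$. Hence each required value is zero or a derivative by a proper subset of $S$. ∎

### A.4 Proof of Proposition 2.5

Consider a call to Algorithm 1 that passes line 1. Then
$$m>2^{1000},\qquad J\le h\le s<m^{0.001},\qquad r\le m^{b/20},\qquad m^J\le(r^{20}m)^{11}.\tag{A.4}$$
In particular, $H_y$ has at most $m^J\le\Gamma$ rows and columns, and the oracle supplies its entries.

*Line 4 accepts with probability at least $1/2$.* The matrix $H_y$ has type $(A,b)$ with $|A|\le10b\lceil m^{1/20}\rceil$. By (A.4), $2|A|+1\le5m^{0.051}\le m^{1/10}$. So in Proposition 2.1,
$$\rho\le r(2|A|+1)^{2b}\le m^{b/4}.$$
On the other hand, $H_y$ has at least $m^{b/2}$ rows and at least $m^{b/2}$ columns.

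Let $y$ be uniform in $V^J$ and independent of the lists. Then the extended lists have independent uniform entries. Permuting positions within the lists preserves this distribution and acts transitively on the rows. Hence all rows have the same probability of not being redundant, and this probability is at most $\rho/m^{b/2}\le m^{-b/4}$. The same holds for columns. Therefore $\mathbb E\,\Phi(\emptyset)\le2m^{-b/4}$. Since $J/55=b/5$, Markov's inequality bounds the probability of rejection by $2m^{-b/20}\le1/2$.

*Containers are small.* The average of $\Phi(xe)$ over $e\in V$ is $\Phi(x)$. So at most $m^{59/60}$ elements satisfy the condition in line 5, and
$$|U|\le|V_x|\le Jm^{1/2}+J+m^{59/60}\le3m^{59/60}\le m^{0.99}.\tag{A.5}$$
There are at most $m^J$ containers.

*Case (a) always finds a container.* Suppose $S'\subseteq V$ contains no reducible tuple of distinct elements. If $|S'|<J$, list $S'$ as a sequence $x$; then $S'\subseteq V_x$. Otherwise, every sequence $x$ of at most $J$ distinct elements of $S'$ extends to a tuple that is not reducible, so $\Phi(x)>0$.

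Suppose that $S'$ lies in no container. Starting from the empty sequence, append an element of $S'\setminus V_x$ to the current sequence $x$, and do this $J$ times. The elements are distinct, and each multiplies $\Phi$ by less than $m^{1/60}$. The final tuple $y$ is not reducible, so
$$1=\Phi(y)<m^{J/60}\,m^{-J/55}<1,$$
a contradiction.

*Queries are correct.* We induct on $m$ and, within a query, on $|S'|$. By (A.5), the inductive hypothesis applies to all children and all temporary sketches. A request for $g_{S'\cup T}$ has $|S'|+|T|\le h$. In case (a), the container includes $S'\cup U$, so its sketch answers the request.

In case (b), the derivative of the corner by $Z$ is the requested value. Any other entry of $H_y$ replaces at least one $y_i$ by an element of $U$. This $y_i$ lies in neither $U$ nor $Z$, and it differs from the other entries of $y$. So each value required by Proposition 2.3 is zero or has the form $g_{S''\cup T''}$, where
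$$S''\subsetneq S',\qquad T''\subseteq U,\qquad |S''|+|T''|\le J+|Z|=|S'|+|T|\le h.$$
It is therefore available from $\mathcal D_{S''}$. Thus every temporary sketch is built with a correct oracle, and line 3 returns $g_S$.

*Running time.* Let $B(m)$ and $Q(m)$ be the worst-case expected numbers of steps of Algorithms 1 and 2 when $|V|\le m$. For $m\le s^{1000}$, both are $r^{O(\ell)}$, because there are at most $(m+1)^s$ values. If Algorithm 1 stops because $h<J$, it stores $m^{O(J)}=(mr)^{O(1)}$ values.

Otherwise, Algorithm 1 makes at most two trials in expectation and has at most $m^J$ children. Algorithm 2 builds at most $2^s$ temporary sketches, and each of their oracle calls costs at most $2^sm^{2J}$ queries. By (A.4) and (A.5), there is an absolute constant $c$ such that for $m>s^{1000}$,
$$B(m)\le(mr)^c\,B(m^{0.99}),\qquad Q(m)\le(mr)^c\,B(m^{0.99})\,Q(m^{0.99}),$$
where we may replace $B$ and $Q$ by the upper bound $r^{O(\ell)}$ on the base range.

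Unroll the first recurrence along $m_i=m^{0.99^i}$. The indices with $m_i\ge r$ contribute at most $\prod_im_i^{2c}=m^{200c}$. There are $O(\ell)$ indices with $2\le m_i<r$, and each contributes at most $r^{2c}$. Hence $B(m)\le(mr^\ell)^{O(1)}$.

The second recurrence now reads $Q(m)\le(mr^\ell)^{O(1)}Q(m^{0.99})$. Repeat the calculation with $r^\ell$ in place of $r$. There are still only $O(\log(\ell\log r))=O(\ell)$ indices with $2\le m_i<r^\ell$. Therefore $Q(m)\le m^{O(1)}r^{O(\ell^2)}$. ∎

### A.5 Proof of Theorem 1.2

If $F=0$, Algorithm 3 is always correct, so let $F\ne0$. Say that a *fault* occurs if the point in line 1 is not generic for $F$, or if $\xi_j$ or a point to which a sketch of $G_j$ is moved is not generic for $G_j$.

Until a fault occurs, every computed value is correct. Indeed, the matrices of order one in Definition 2.2 ensure that line 1 does not stop and that $G_j(0,\xi_j)\ne0$. So (2.1) gives the right $\delta_j$. The remaining computations are justified in Sections 2.1 and 2.4 and by Proposition 2.5.

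Each iteration of line 2 uses $O(n2^sB(n))$ evaluations of $G_{j+1}$ in expectation. Each evaluation takes $O(n^22^sB(n)Q(n))$ steps in expectation. So the expected number of steps before termination or the first fault is at most some explicit bound
$$T_0=L\,n^{O(1)}r^{O(\ell^2)},$$
which does not depend on $K$. We stop the algorithm after $T=10T_0$ steps. By Markov's inequality, it is stopped without a fault with probability at most $1/10$.

It remains to choose $K$. Let $\Delta=N\Gamma$. Definition 2.2 involves at most $\Delta(2^nN+1)^{\Delta^2}$ determinants, each of degree at most $n\Delta$. By the Schwartz–Zippel lemma, a uniform point fails to be generic for a given $G_j$ with probability at most
$$\theta=n\Delta^2(2^nN+1)^{\Delta^2}/|K|.$$

Consider the $i$th evaluation from the sketch of $G_j$, where $i\le T$; add dummy evaluations if fewer are made. Its vector $\eta$ is drawn after $\xi_j$ and the target $z$ are fixed. So for each $\lambda\neq0$, the point $z+\lambda\eta$ is uniform and independent of $\xi_j$. Every point on the way takes its first coordinates from $z+\lambda\eta$ and the rest from $\xi_j$, so it is uniform too. A union bound shows that a fault has probability at most $3LT(n+1)^2\theta$.

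Let $K$ be the smallest extension of $\mathbb F_p$ for which this is at most $1/10$. Then $|K|>n+1$ and $\log|K|=(nr)^{O(1)}+O(\log(LT))$. For fixed $p$, the field can be constructed deterministically in time polynomial in $\log|K|$ (Shoup, 1990). Each step other than an oracle call therefore takes $(nr\log(LT))^{O(1)}$ bit operations. Since $L=O(n+\log W)$, the running time is as claimed, and the error probability is at most $1/5$. ∎
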